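\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\SS{\mathbb{S}}
\def\P{\mathrm{P}}
\def\TC{\mathrm{TC}}
\def\emb{\mathrm{Emb}}
\def\map{\mathrm{Map}}
\def\aut{\mathrm{Aut}}
\def\sgn{\mathrm{sgn}}
\def\lay{\mathcal{D}}
\def\colim{\mathop{\mathrm{colim}}\nolimits}

\title{Two Euler classes determine the Euclidean embedding dimension
of a manifold, up to three units, in the $3/4$ range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $2n\geq3m+3$, the Haefliger--Weber theorem decides whether a closed
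$m$-manifold $M$ embeds in $\R^n$ by means of one cohomotopy Euler class
on the deleted square of $M$. In the next range, the known complete
obstruction is secondary and depends on choices. This paper shows that
primary classes still govern the problem there, up to three dimensions.
If $3n\geq4m+2$, and there are a $\Z/2$-map
$M^2\setminus\Delta\to S^{n-1}$ and a $\Z/3$-map
$M^3\setminus\Delta\to S^{2n-1}$, then $M$ embeds piecewise linearly in
$\R^{n+3}$. The two maps need not be related to each other, and no
connectivity assumption is made on $M$. For mod $2$ homology spheres,
the analogous conditions at the primes $3$, $5$ and $7$ suffice, up to a
bounded error, down to the ratio $9/8$. As a second result, a closed
manifold embeds smoothly in $\R^{n+2}$ if it has an immersion in $\R^n$,
$3n\geq4m$, of codimension at least two whose double and triple point
manifolds bound.
\end{abstract}

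\section{Main results}\label{main}

Throughout, $M$ is a closed connected piecewise linear (PL) manifold of
dimension $m\geq2$, and $\emb(M)$ is the least $n$ for which $M$ has a PL
embedding in $\R^n$. Let $V_k\subset\R^k$ be the hyperplane where the
coordinates add up to zero, with its action of the symmetric group
$\Sigma_k$. For a prime $p$, the cyclic subgroup $C_p\subset\Sigma_p$ acts
freely on the unit sphere $S(nV_p)=S^{(p-1)n-1}$. It also acts freely on
the complement in $M^p$ of the thin diagonal $\Delta=\{(b,\ldots,b)\}$.

\begin{definition}[compare \cite{Wu}]\label{wudef}
The $p$-th Wu level of $M$, $w_p(M)$, is the least $n$ for which there is
a $C_p$-equivariant map $M^p\setminus\Delta\to S(nV_p)$.
\end{definition}

An injective map $f\colon M\to\R^n$ yields such a map: subtract from
$(f(b_1),\ldots,f(b_p))$ its barycenter, and normalize. Hence
$w_p(M)\leq\emb(M)$ for every $p$. Conversely, by Haefliger and
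Weber~\cite{Ha,We}, the inequality $w_2(M)\leq n$ implies $\emb(M)\leq n$
when $2n\geq3m+3$. The main result lowers the ratio $3/2$ to $4/3$.

\begin{theorem}\label{thmA}
Let $3n\geq4m+2$. If $w_2(M)\leq n$ and $w_3(M)\leq n$, then $M$ has a PL
embedding in $\R^{n+3}$, and in $\R^{n+2}$ if $n-m$ is odd. Consequently,
$$
\max\{w_2(M),w_3(M)\}\leq\emb(M)\leq
\max\left\{w_2(M),w_3(M),\left\lceil\tfrac{4m+2}{3}\right\rceil\right\}+3.
$$
\end{theorem}

In this range each hypothesis $w_p(M)\leq n$ is a stable problem. It is
equivalent to the vanishing of the cohomotopy Euler class of the bundle
with fiber $nV_p$ over $(M^p\setminus\Delta)/C_p$ (see~\cite{Cr}). Only
this vanishing is used in the proof.

\begin{remark}\label{lens}
A classical computation shows that $w_3$ cannot be left out. Let $M$ be
the lens space $S^{2k+1}/C_3$ with $k=3^s$, $s\geq1$. Then
$M^2\setminus\Delta$ has the mod $2$ homology of $S^m$. So for $n=m+2$ the
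Euler class of $nV_2$ vanishes at $2$ for dimensional reasons, and at odd
primes by transfer. Thus $w_2(M)\leq m+2$. On the other hand, the total
mod $3$ Steenrod power of the normal Thom class $U$ is
$(1+y^2)^{-k-1}U=(1+y^2)^{-1}U$, where $y$ generates $H^2(M;\F_3)$. Hence
$\mathcal{P}^{(k-1)/2}U\neq0$, which forces $\emb(M)\geq(3m-3)/2$.
\end{remark}

The ratio $4/3$ is the value at $p=2$ of $p^2/(p^2-1)$. It can be lowered
when the small primes play no role in $M$. Say that $M$ is {\em $p$-split
in codimension $c$} if it is orientable and there is a map
$S^{m+c}\to\Sigma^cM$ of degree prime to $p$. For instance, mod $p$
homology spheres, and products of these, are $p$-split in every positive
codimension. Theorem~\ref{thmA} is contained in the case $r=3$ of:

\begin{theorem}\label{thmB}
Let $r\geq3$ and $m\leq r(c-1)+1$. Assume that each prime $p\leq r$
satisfies at least one of the following conditions:
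\begin{itemize}
\item[{\em(a)}] $p^2>r$ and $w_p(M)\leq m+c$;
\item[{\em(b)}] $M$ is $p$-split in codimension $c$.
\end{itemize}
Then $M$ has a PL embedding in $\R^{m+c+r}$, and in $\R^{m+c+r-1}$ if $c$
is odd.
\end{theorem}

For example, with $r=8$: if $M$ is a mod $2$ homology sphere,
$8n\geq9m+7$, and $w_p(M)\leq n$ for $p=3,5,7$, then $\emb(M)\leq n+8$.

\smallskip
A smooth version requires tangential data. Indeed, for even $l$ there are
smooth $2l$-manifolds which have PL embeddings in $\R^{2l+2}$ but no
smooth embedding in $\R^{3l-1}$ (\cite[Theorem~2.7]{Sk}). So let $M$ be
smooth, and let $f\colon M\looparrowright\R^n$ be an immersion with normal
bundle $\nu$ and Pontryagin--Thom class $x_f\in\pi_n^s(M^\nu)$. Write
$D_kY=(Y^{\wedge k})_{h\Sigma_k}$. By~\cite{KS}, the James--Hopf invariant
$j_k(x_f)\in\pi^s_n(D_kM^\nu)$ is the bordism class of the $k$-fold point
manifold of $f$, with its normal structure and its map to
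$(M^k)_{h\Sigma_k}$.

\begin{theorem}\label{thmC}
Let $3n\geq4m$ and $n\geq m+2$. If the double point class $j_2(x_f)$ is
zero, and the triple point class $j_3(x_f)$ is zero after localization at
$3$, then $M$ embeds smoothly in $\R^{n+2}$ with normal bundle
$\nu\oplus\R^2$.
\end{theorem}

The additive constants in these theorems are not claimed to be optimal.
Whether the ratio $4/3$ is optimal is also left open; see
Remark~\ref{limit}.

\section{Wu levels, $\TC^S$, and the embedding tower}\label{context}

For the real projective space $\P^m$, the level $w_2(\P^m)$ is the
symmetric topological complexity $\TC^S(\P^m)$ (\cite{GL}).
Gonz\'alez~\cite{Go} views the corresponding Euler class as the first
obstruction in the Goodwillie--Weiss tower~\cite{GW}. In Projects~3 and~4
of that paper he asks for a manageable form of the next obstruction, and
for descriptions of the higher stages resembling the one by equivariant
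maps to a sphere. Theorems~\ref{thmA} and~\ref{thmC} give an answer for
the existence problem at the third stage, for all closed manifolds, at the
price of a bounded change of dimension. They do not improve the tables for
$\P^m$ itself, whose embedding dimension lies in the metastable range or
at its edge.

The closest earlier result is Munson's~\cite{Mu}. For $3n\geq4m+5$ he
attaches to each isovariant map $M\times M\to\R^n$ a twisted cobordism
class whose vanishing produces a smooth embedding in $\R^n$. That theorem
loses no dimensions, but its obstruction is secondary: it has to be
examined for every isovariant map. As for primary conditions, the deleted
product criterion fails for polyhedra outside the metastable
range~\cite{SSS}. For $d$-connected closed PL manifolds Skopenkov has
extended it to a range larger by about $d/2$ dimensions; see~\cite{Sk}. He
has also shown that all the multiple deleted product invariants together
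do not classify PL embeddings up to isotopy~\cite{Sk2}.

The proofs below use Browder's reduction of the embedding problem to the
desuspension of a normal invariant~\cite{Br}. Its relation to the
Goodwillie tower of the identity was studied by Klein~\cite{K2}. The
category $\mathcal{C}$ of Section~\ref{diagonals} is, for $p=2$, the model
of metastable homotopy theory found in~\cite{K1,He,Ne}; see~\cite{PT} for a
related treatment of Poincar\'e thickenings in the metastable range. The
use of Sylow subgroups to discard the multiplicities which are not prime
powers goes back to \"Ozaydin~\cite{Oz}.

The point of the present paper is the following. After localizing at $p$
and suspending a bounded number of times, the $p$-fold diagonal alone
controls desuspension below weight $p^2$. No coherence with the other
diagonals is needed, and such a diagonal is exactly what Wu's condition
provides. Section~\ref{hopf} proves the desuspension statement.
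Section~\ref{diagonals} turns Wu's condition into a $p$-local spherical
fibration over $M$. Section~\ref{proofs} assembles the primes and proves
the theorems.

\section{Hopf maps and desuspension}\label{hopf}

Fix a prime $p$. In this section homotopy groups, and integral homology
groups, are localized at $p$, and $Y$ is a simply connected pointed CW
complex. Write $QY=\Omega^\infty\Sigma^\infty Y$ and
$Q_pY=\Omega^\infty(\Sigma^\infty Y)_{(p)}$. Recall Snaith's natural
splitting $\Sigma^\infty QY\simeq\bigvee_{k\geq1}\Sigma^\infty D_kY$
(\cite{Sn}).

\begin{definition}\label{hopfdef}
A Hopf map at $p$ is a natural pointed map $j\colon Q_pY\to Q_pD_pY$,
together with a natural null-homotopy of its restriction to $Y$, such that
the adjoint $\Sigma^\infty QY\to(\Sigma^\infty D_pY)_{(p)}$ is a $p$-local
equivalence on the Snaith summand $\Sigma^\infty D_pY$.
\end{definition}

The localization of the James--Hopf map $j_p$ is one example; another is
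constructed in Section~\ref{diagonals}. Fix a Hopf map $j$, let $F(Y)$ be
its homotopy fiber, and let $G(Y)$ be the homotopy fiber of the natural
map $Y\to F(Y)$.

The following facts about Goodwillie towers $\{P_kH\}$ will be used. Here
$I$ is the identity functor.
\begin{itemize}
\item[(G1)] $P_k$ preserves fiber sequences. If $H$ is reduced and
finitary, its $k$-th layer is
$\lay_kH(Y)=\Omega^\infty(\partial_kH\wedge Y^{\wedge k})_{h\Sigma_k}$.
The suspension map $H(Y)\to\Omega H(\Sigma Y)$ is natural in $H$. On
$\lay_kH$ it is induced by the diagonal of $S^1$, that is, by the
inclusion $a_k\colon S^0\to S^{V_k}$ (\cite{G3}).
\item[(G2)] Non-equivariantly, $\partial_kI$ is a finite wedge of spheres
of dimension $1-k$. If $Y$ is $(c-1)$-connected, the fiber of
$Y\to P_kI(Y)$ is $(k+1)(c-1)$-connected (\cite{G3,Jo}).
\item[(G3)] If $c$ is odd and $k$ is not a power of $p$, then
$\lay_kI(S^c)$ is $p$-locally contractible (\cite{AM}).
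\end{itemize}
The transfer is used in the following form.
\begin{itemize}
\item[(T)] Let $P$ be a Sylow $p$-subgroup of $\Sigma_k$. A $p$-local
spectrum $Z$ with a $\Sigma_k$-action is a natural retract of
$(\Sigma_k/P)_+\wedge Z$. Hence $Z_{hP}\to Z_{h\Sigma_k}$ is split
surjective, while $Z^{h\Sigma_k}\to Z^{hP}$ and $Z^{t\Sigma_k}\to Z^{tP}$
are split injective.
\end{itemize}

The functor $F$ has only two nonzero derivatives, $\partial_1F=\SS_{(p)}$
and $\partial_pF=\SS^{-1}_{(p)}$. So $p$-locally $\partial_1G$ is trivial,
$\partial_kG\simeq\partial_kI$ for $k\neq1,p$, and there is a fiber
sequence
\begin{equation}\label{dp}
\SS^{-2}\longrightarrow\partial_pG\longrightarrow\partial_pI.
\end{equation}
Moreover, if $Y$ is $(c-1)$-connected and $k\geq3$, then
\begin{equation}\label{conv}
\pi_i\big(\mathrm{fiber}(G(Y)\to P_kG(Y))\big)=0
\quad\mbox{for } i\leq(k+1)(c-1).
\end{equation}
For $k\geq p$ this is (G2), as $F=P_kF$. For $3\leq k<p$ there is the
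further contribution $\Omega^2Q_pD_pY$, whose homotopy starts in degree at
least $pc-2>(k+1)(c-1)$.

Let $K$ denote the mod $p$ chains of $\partial_pG$, a homologically
bounded complex of $\F_p[\Sigma_p]$-modules.

\begin{lemma}\label{sphere}
The hyperhomology $H_*(\Sigma_p;K\otimes\sgn)$ is zero. For odd $c\geq3$,
the map $S^c_{(p)}\to F(S^c)$ is $(p^2(c-1)+1)$-connected.
\end{lemma}

\begin{proof}
Let $c\geq3$ be odd. For $1<k<p$ the space $D_kS^c$ is $p$-locally
acyclic, because the sign representation has no coinvariants. For $k>p$ it
is $((p+1)c-1)$-connected. So the pair $(QS^c,S^c)$ is $p$-locally
$(pc-1)$-connected. By Definition~\ref{hopfdef}, the map
$QS^c/S^c\to Q_pD_pS^c$ is a homology isomorphism below degree $(p+1)c$.
Homotopy excision and Whitehead's theorem then show that
$$
\pi_i(QS^c,S^c)\longrightarrow\pi_i(Q_pD_pS^c)=\pi_i(Q_pS^c,F(S^c))
$$
is an isomorphism for $i\leq(p+1)c-2$. Thus $\pi_iG(S^c)=0$ for
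$i\leq(p+1)c-4$.

By (G3), the only layer of $P_{p^2-1}G(S^c)$ which can be $p$-locally
nontrivial is the $p$-th. So~(\ref{conv}) gives
\begin{equation}\label{onelayer}
\pi_iG(S^c)\cong\pi_i\big((\partial_pG\wedge S^{pc})_{h\Sigma_p}\big)
\quad\mbox{for } i\leq p^2(c-1).
\end{equation}
The spectrum on the right is therefore $p$-locally
$((p+1)c-4)$-connected. Its mod $p$ homology in degree $pc+i$ is
$H_i(\Sigma_p;K\otimes\sgn)$, which must then vanish for $i\leq c-4$.
These groups do not depend on $c$, so they all vanish. It follows that the
spectrum in~(\ref{onelayer}), which is bounded below and of finite type,
is $p$-locally contractible for every odd $c$. Now~(\ref{onelayer}) gives
the second assertion.
\end{proof}

\begin{lemma}\label{null}
For $1<k<p^2$, the suspension $\lay_kG(Y)\to\Omega\lay_kG(\Sigma Y)$ is
zero on homotopy groups. If $p=2$, the homotopy groups of $\lay_2G(Y)$ are
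themselves zero.
\end{lemma}

\begin{proof}
Put $Z=(\partial_kG)_{(p)}$. By (G1) and (T), it is enough to show that
$a_k\wedge Z\colon Z\to S^{V_k}\wedge Z$ is null as a map of spectra with
an action of a Sylow $p$-subgroup $P$. If $k$ is not a power of $p$, then
$P$ is not transitive on $\{1,\ldots,k\}$. It therefore fixes a nonzero
vector of $V_k$, and $a_k$ is already null. This leaves $k=p$.

If $p=2$, the lowest nonzero homology group of $K$ would have nonzero
$C_2$-coinvariants, contrary to Lemma~\ref{sphere}. So $Z\simeq0$.

Let $p$ be odd. The Tate groups $\widehat H^*(\Sigma_p;K\otimes\sgn)$ are
periodic, and agree with the hyperhomology groups in high homological
degrees. So they vanish by Lemma~\ref{sphere}. They are the invariants of
the Weyl group $\F_p^\times$ in $\widehat H^*(C_p;K\otimes\sgn)$.
Multiplication by the periodicity class in $H^2(C_p;\F_p)$ permutes the
eigenspaces of $\F_p^\times$ transitively, so that
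$\widehat H^*(C_p;K)=0$. The norm then gives
$H_i(C_p;K)\cong H^{-i}(C_p;K)$.

By~(\ref{dp}) and (G2), the homology of $K$ lies in degrees $1-p$ and
$-2$. Hence $H_i(Z_{hC_p};\F_p)=H_i(C_p;K)$ is zero for $i>-2$. The ring
$\Z_{(p)}[C_p]$ is local, so $Z$ can be built from free $p$-local
$C_p$-cells, one for each element of a basis of $H_*(Z_{hC_p};\F_p)$. All
these cells have dimension at most $-2$. But $S^{V_p}\wedge Z$ is
$(-1)$-connected, as $\dim V_p=p-1$. Thus every $C_p$-map
$Z\to S^{V_p}\wedge Z$ is null.
\end{proof}

\begin{proposition}\label{desusp}
Let $3\leq r<p^2$, let $Y$ be $(c-1)$-connected with $c\geq2$, and let
$c<n\leq(r+1)c$. Suppose that $x\in\pi_n^s(Y)$ satisfies $j_*x=0$. If $p$
is odd, suppose also that the reduced diagonal of $Y$ sends $x$ to zero in
$\pi_n^s(Y\wedge Y)$. Then $x$ is the stabilization of an element of
$\pi_{n+r-2}(\Sigma^{r-2}Y)$.
\end{proposition}

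\begin{proof}
Lift $x$ to $\tilde x\in\pi_nF(Y)$, and let $o\in\pi_{n-1}G(Y)$ be the
boundary of $\tilde x$. Let $o_i\in\pi_{n+i-1}G(\Sigma^iY)$ be the
$i$-fold suspension of $o$. Up to sign, it is the boundary of the $i$-fold
suspension of $\tilde x$. So it suffices to show that $o_{r-2}=0$.

First, $o$ maps to zero in $\pi_{n-1}P_2G(Y)$. For $p=2$ this group is
trivial by Lemma~\ref{null}. For odd $p$ one has $P_2F=Q_p$, so the image
of $o$ is the obstruction to lifting $x$ to $P_2I(Y)$. That obstruction is
the stable Hopf invariant of $x$ in $\pi_n^s(D_2Y)$. Its transfer to
$\pi_n^s(Y\wedge Y)$ is, up to sign, the image of $x$ under the reduced
diagonal (see~\cite{CR}). The transfer is injective at odd primes, so the
obstruction vanishes.

Next, let $3\leq k\leq r$, and suppose that $o_{k-3}$ maps to zero in
$P_{k-1}G$. Its image in $P_kG$ then comes from $\lay_kG$. By
Lemma~\ref{null}, $o_{k-2}$ maps to zero in $P_kG$. By induction,
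$o_{r-2}$ comes from the fiber of $G\to P_rG$ at $\Sigma^{r-2}Y$. This
space is $(c+r-3)$-connected, and $n+r-3\leq(r+1)(c+r-3)$. So $o_{r-2}=0$
by~(\ref{conv}).
\end{proof}

\section{From Euler classes to spherical fibrations}\label{diagonals}

In this section spectra are $p$-local, and categories, limits and colimits
are understood in the $\infty$-categorical sense. For a spectrum $X$ there
is the norm sequence
$$
D_pX\longrightarrow(X^{\wedge p})^{h\Sigma_p}\longrightarrow
T(X)=(X^{\wedge p})^{t\Sigma_p}.
$$
By (T), the functor $T$ is a retract of $X\mapsto(X^{\wedge p})^{tC_p}$,
so it is exact. The composite $\SS\to\SS^{h\Sigma_p}\to T(\SS)$ therefore
extends uniquely to a natural map $X\to T(X)$, the Tate diagonal
(\cite[Section~III.1]{NS}). Put
$$
\Gamma X=X\times_{T(X)}(X^{\wedge p})^{h\Sigma_p}.
$$
There is a natural fiber sequence $D_pX\to\Gamma X\to X$. By construction,
$1\in\Omega^\infty\SS$ has a preferred lift to $\Omega^\infty\Gamma\SS$.
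Yoneda's lemma extends it to a natural pointed section
$N\colon\Omega^\infty X\to\Omega^\infty\Gamma X$, whose second component
is $u\mapsto u^{\wedge p}$.

A {\em diagonal} on $X$ is a section $\delta\colon X\to\Gamma X$ in
spectra. Let $\mathcal{C}$ be the category of pairs $(X,\delta)$. Its
colimits are computed on underlying spectra, with diagonal
$\colim X_b\to\colim\Gamma X_b\to\Gamma(\colim X_b)$. For $(X,\delta)$ in
$\mathcal{C}$, the difference of the two sections $N$ and
$\Omega^\infty\delta$ is a map
$$
j=N-\Omega^\infty\delta\colon\ \Omega^\infty X\longrightarrow
\Omega^\infty D_pX.
$$
Let $F(X,\delta)$ be its fiber.

For a pointed space $Y$, the restriction of $N$ to $Y\to Q_pY$ is adjoint
to a diagonal $\delta_Y$ on $\Sigma^\infty Y$. This defines a
colimit-preserving functor from pointed spaces to $\mathcal{C}$. A
morphism $(\Sigma^\infty Y,\delta_Y)\to(X,\delta)$ is a map $g$ together
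with a homotopy $\Gamma(g)\delta_Y\simeq\delta g$ over $g$. So the
naturality of $N$ gives
\begin{equation}\label{adj}
\map_{\mathcal{C}}\big((\Sigma^\infty Y,\delta_Y),(X,\delta)\big)\simeq
\map_*\big(Y,F(X,\delta)\big).
\end{equation}

\begin{lemma}\label{ishopf}
For $(X,\delta)=(\Sigma^\infty Y,\delta_Y)$, the map $j$ is a Hopf map at
$p$.
\end{lemma}

\begin{proof}
The null-homotopy on $Y$ comes from the definition of $\delta_Y$. On the
Snaith summand, the adjoint of $j$ is a natural self-map of the
homogeneous functor $\Sigma^\infty D_pY$. It is an equivalence provided it
is one on $p$-th cross effects of spheres.

Take for $Y$ a wedge of $p$ spheres of the same even dimension, with
fundamental classes $y_1,\ldots,y_p$. The cross effect is a sphere, whose
homology generator corresponds to the Pontryagin product
$y_1\cdots y_p\in H_*(QY)$. Let
$\varepsilon\colon\Sigma^\infty\Omega^\infty X\to X$ be the evaluation.
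The adjoint of $j$, followed by the norm $D_pX\to X^{\wedge p}$, is
$$
\varepsilon^{\wedge p}\circ\Delta_{QY}-\Delta_Y\circ\varepsilon,
$$
where $\Delta$ denotes the reduced $p$-fold diagonal. Since $\varepsilon$
kills Pontryagin products, this sends $y_1\cdots y_p$ to
$\sum_\sigma y_{\sigma(1)}\otimes\cdots\otimes y_{\sigma(p)}$. That is
also the norm of the generator. So the self-map has degree one on the
cross effect.
\end{proof}

From now on $F$ and $j$ refer to this Hopf map, so that
$F(Y)=F(\Sigma^\infty Y,\delta_Y)$.

\smallskip
Poincar\'e duality is needed in the following form
(see~\cite[Chapter~18]{MS}). Write $(-)^\vee$ for the Spanier--Whitehead
dual, and interpret quotients as homotopy cofibers. A closed PL manifold
$W$ carries the local system of spectra
$\omega_b=(W/(W\setminus b))^\vee\simeq\SS^{-\dim W}$.
\begin{itemize}
\item[(D1)] For a compact subpolyhedron $A\subset W$, the canonical map
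$\colim_A\omega\to(W/(W\setminus A))^\vee$ is an equivalence. It is
natural for homeomorphisms of the pair. In particular,
$\colim_W\omega\simeq(W_+)^\vee$.
\item[(D2)] For every local system $E$ on $W$, evaluation on the unit of
$(W_+)^\vee$ is an equivalence from the space of maps $\omega\to E$ to
$\Omega^\infty\colim_WE$.
\end{itemize}
Take $W=M$. For $n=m+c$, put
$$
L=\Sigma^n\omega,\qquad X=\colim_ML=\Sigma^n(M_+)^\vee,
$$
and let $x\in\pi_nX$ be the suspension of the unit. Thus $L$ is the stable
normal fibration of $M$, normalized to have fiber $\SS^c$, and $x$ is its
normal invariant. The same notation is used integrally in
Section~\ref{proofs}.

\begin{proposition}\label{euler}
If $w_p(M)\leq n$, then the local system $L$ admits a diagonal
$\{\delta_b\}_{b\in M}$ such that $j_*x=0$ for the induced diagonal on
$X$.
\end{proposition}

\begin{proof}
Apply (D1) to the pair $(M^p,\Delta)$. This gives a cofiber sequence of
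spectra with $\Sigma_p$-action
\begin{equation}\label{cofiber}
\colim_ML^{\wedge p}\longrightarrow X^{\wedge p}\longrightarrow
B=S^n\wedge S^{nV_p}\wedge\big((M^p\setminus\Delta)_+\big)^\vee.
\end{equation}
The space $M^p\setminus\Delta$ is $C_p$-equivalent to a finite free
complex. So $B^{tC_p}\simeq0$, and $B^{t\Sigma_p}\simeq0$ by (T). As $M$
is a finite complex, $\colim_M$ commutes with homotopy fixed points, Tate
constructions and pullbacks. Hence~(\ref{cofiber}) yields a cofiber
sequence
\begin{equation}\label{assembly}
\colim_M\Gamma L\stackrel{\alpha}{\longrightarrow}\Gamma X
\longrightarrow B^{h\Sigma_p},
\end{equation}
in which the assembly map $\alpha$ is a map over $X$.

Consider the lift $N\circ x\colon S^n\to\Omega^\infty\Gamma X$ of $x$. Its
component in $(X^{\wedge p})^{h\Sigma_p}$ is the diagonal
$S^n\to S^{np}=S^n\wedge S^{nV_p}$ followed by $x^{\wedge p}$. Its image
in $\pi_nB^{h\Sigma_p}$ is therefore the Euler class
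$$
(M^p\setminus\Delta)_+\longrightarrow S^0\longrightarrow S^{nV_p}.
$$
A $C_p$-map $M^p\setminus\Delta\to S(nV_p)$ makes this composite
$C_p$-equivariantly null. By (T), the Euler class is zero. So
by~(\ref{assembly}) there is a lift $y\colon\SS^n\to\colim_M\Gamma L$ of
$x$ such that $\alpha y$ and $N\circ x$ are homotopic as lifts of $x$.

Now apply (D2) to the map of local systems $\Gamma L\to L$. It identifies
lifts of $x$ to $\colim_M\Gamma L$ with lifts of the identity of $L$ to
$\Gamma L$. Thus $y=(\colim_M\delta_b)\circ x$ for a diagonal
$\{\delta_b\}$ on $L$. The induced diagonal on $X$ is
$\delta=\alpha\circ\colim_M\delta_b$. Hence $\delta x$ and $N\circ x$ are
homotopic lifts of $x$, which means that $j_*x=0$.
\end{proof}

A {\em $p$-local desuspension} of $L$ is a family $\xi=\{\xi_b\}_{b\in M}$
of pointed spaces equivalent to $S^c_{(p)}$, together with an equivalence
$\Sigma^\infty\xi\simeq L$. Its Thom space is the pointed colimit
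$Y=\colim_M\xi$. This is $(c-1)$-connected, and $\Sigma^\infty Y\simeq X$.
Integral desuspensions are defined in the same way.

\begin{corollary}\label{local}
Let $c\geq3$ be odd, $3\leq r<p^2$, and $m\leq r(c-1)+1$. If
$w_p(M)\leq n=m+c$, then $L$ has a $p$-local desuspension, with Thom space
$Y$, such that $x$ is the stabilization of an element of
$\pi_{n+r-2}(\Sigma^{r-2}Y)$.
\end{corollary}

\begin{proof}
Any two diagonals on $\SS^c$ are homotopic, because $\pi_cD_p\SS^c=0$. So
the family given by Proposition~\ref{euler} is classified by a map
$M\to B\aut_{\mathcal{C}}(\SS^c,\delta_{S^c})$. By~(\ref{adj}), the map
$$
\aut_*(S^c_{(p)})\longrightarrow\aut_{\mathcal{C}}(\SS^c,\delta_{S^c})
$$
is the restriction of $\Omega^cS^c_{(p)}\to\Omega^cF(S^c)$ to the
components of invertible degree. By Lemma~\ref{sphere} it is
$(p^2-1)(c-1)$-connected. Its delooping is then at least $m$-connected, so
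the classifying map lifts.

This gives a desuspension $\xi$ of $L$ whose own diagonals
$\delta_{\xi_b}$ form the family $\{\delta_b\}$. On passing to colimits,
$\delta_Y$ is the diagonal of Proposition~\ref{euler}. Hence $j_*x=0$.

The stable reduced diagonal $\Sigma^\infty Y\to\Sigma^\infty(Y\wedge Y)$
factors through $\colim_M(L\wedge L)^{h\Sigma_2}$. If $p$ is odd, this
spectrum is contractible, since the transposition has degree $-1$ on
$S^c\wedge S^c$. Finally, $n\leq(r+1)c$. So Proposition~\ref{desusp}
applies.
\end{proof}

\section{Proofs of Theorems~\ref{thmA}, \ref{thmB} and~\ref{thmC}}
\label{proofs}

The passage from homotopy theory to embeddings rests on the following
result of surgery theory; see~\cite{Br} and~\cite[Chapter~11]{Wa}.

\begin{theorem}[Browder, Casson, Sullivan, Wall]\label{surgery}
Let $\eta$ be a spherical fibration over $M$ with fiber $S^{k-1}$,
$k\geq3$, and let $u\in\pi_{m+k}(M^\eta)$.
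\begin{itemize}
\item[{\em1.}] If $\eta$ is stably the normal fibration of $M$ and $u$ has
degree one, then $M$ has a PL embedding in $S^{m+k+1}$.
\item[{\em2.}] If $M$ is smooth, $\eta$ is a vector bundle stably
isomorphic to the normal bundle, and $u$ stabilizes to the corresponding
Pontryagin--Thom class, then $M$ embeds smoothly in $S^{m+k+1}$ with
normal bundle $\eta\oplus\R$.
\end{itemize}
\end{theorem}

(The underlying Poincar\'e embedding has the fiberwise suspension of
$\eta$ as normal fibration, and $M^\eta\cup_ue^{m+k+1}$ as complement. As
the codimension is at least three, there is no restriction on $\pi_1M$.)

\begin{proof}[Proof of Theorems~\ref{thmA} and~\ref{thmB}]
Theorem~\ref{thmA} follows from Theorem~\ref{thmB} with $r=3$ and $c=n-m$.
In Theorem~\ref{thmB} one has $c\geq2$, since $m\geq2$. The hypotheses
persist when $c$ is replaced by $c+1$. So it is enough to embed $M$ in
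$\R^{m+c+r-1}$ when $c\geq3$ is odd. Put $n=m+c$.

\smallskip\noindent{\em Step 1: the conclusion of Corollary~\ref{local}
holds at every prime $p$.} Under condition (a), this is the corollary
itself. If $p>r$, then (a) is automatic. Indeed, $(p-1)c\geq rc>m$, so the
free complex $M^p\setminus\Delta$ has dimension $pm\leq(p-1)n-1$, and it
maps equivariantly to $S(nV_p)$.

Under condition (b), the splitting $\Sigma^c(M_+)\simeq\Sigma^cM\vee S^c$
gives a map $u\colon S^n\to\Sigma^c(M_+)$ of degree prime to $p$. By (D2),
the stabilization of $u$ is $(\colim_Mg)\circ x$ for a map $g$ from $L$ to
the constant system $\SS^c$. As $M$ is connected and orientable,
$\colim_Mg$ acts on $H_n$ by the fiber degree of $g$. That degree is
therefore prime to $p$, and $g$ is a $p$-local equivalence. It exhibits
the constant family $S^c_{(p)}$ as a $p$-local desuspension of $L$, for
which $x$ is the stabilization of $u$.

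\smallskip\noindent{\em Step 2: assembling the primes.} Integral
desuspensions of $L$ are lifts of its classifying map through
$$
B\aut_*(S^c)\longrightarrow B\aut(\SS^c).
$$
Since $c\geq3$ is odd, the fiber $\Phi$ of this map is simply connected
and has finite homotopy groups. The corresponding $p$-local map has fiber
$\Phi_{(p)}$, and $\Phi\simeq\prod_p\Phi_{(p)}$. So the space of integral
desuspensions is the product of the spaces of $p$-local ones. Let $\xi$ be
the integral desuspension determined by those of Step~1, and let $Y$ be
its Thom space.

The $p$-local Thom spaces of Step~1 are the localizations of $Y$. Thus the
class of $x$ in the cokernel of
$$
\pi_{n+r-2}(\Sigma^{r-2}Y)\longrightarrow\pi_n^s(Y)
$$
vanishes after localization at every prime. It is therefore zero, and $x$
is the stabilization of some $u\in\pi_{n+r-2}(\Sigma^{r-2}Y)$.

\smallskip\noindent{\em Step 3: surgery.} Let $\eta$ be the $(r-3)$-fold
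fiberwise suspension of $\xi$, with its base points forgotten. Its fiber
is $S^{k-1}$ with $k=c+r-2$, and its Thom space is $\Sigma^{r-2}Y$. It is
stably the normal fibration of $M$, and $u$ has degree one because $x$
does. Theorem~\ref{surgery}(1) embeds $M$ in $S^{m+c+r-1}$, and hence in
$\R^{m+c+r-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Put $c=n-m$ and $Y=M^\nu$. Then $Y$ is $(c-1)$-connected and $n\leq4c$.
Apply Proposition~\ref{desusp} at each prime $p$, with $r=3$ and with the
James--Hopf map $j_p$ as Hopf map. The condition $j_p(x_f)=0$ holds
$p$-locally by hypothesis if $p\leq3$, and because $n<pc$ if $p\geq5$. The
image of $x_f$ under the reduced diagonal is, up to sign, the transfer of
$j_2(x_f)$, so it is zero.

Thus $x_f$ lies in the image of $\pi_{n+1}(\Sigma Y)$ at every prime, and
hence integrally. Since $\Sigma Y$ is the Thom space of $\nu\oplus\R$,
Theorem~\ref{surgery}(2) completes the proof.
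\end{proof}

\begin{remark}\label{limit}
The argument stops at the layer $k=p^2$. A Sylow $p$-subgroup of
$\Sigma_{p^2}$ is transitive, so the transfer argument of Lemma~\ref{null}
does not apply. The Hopf map $j$ does not see that layer either. It is
natural to expect that, below the ratio $4/3$, the difference between
$\emb(M)$ and $\max_pw_p(M)$ is unbounded. No such examples are
constructed here.
\end{remark}

\end{document}
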